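\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{ex}{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Common finite covers of closed $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a local-to-global criterion for two $3$-manifolds glued from arithmetic hyperbolic pieces to have a common finite cover. With it we show that commensurability is decidable for all closed $3$-manifolds.\footnote{AMS classification numbers: 57K30, 57M10, 20F10, 11F06}
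\end{abstract}

\section{Introduction}

Two closed $3$-manifolds are {\it commensurable} if they have homeomorphic finite covers. Two groups are commensurable if they have isomorphic subgroups of finite index.

G\'omez-Larra\~naga, Gonz\'alez-Acu\~na and Heil \cite{GGH} compare $3$-manifolds with $2$-stratifolds, which are glued from surfaces along circles according to a bicolored graph. They find that only connected sums of lens spaces, $S^2$-bundles over $S^1$ and copies of $P^2\times S^1$ have such a spine. Up to finite covers this list has three members: $S^3$, $S^2\times S^1$ and $(S^2\times S^1)\#(S^2\times S^1)$. Every other commensurability class involves an aspherical manifold. There the relevant graph records how geometric pieces are glued along tori. These graphs can be compared up to homeomorphism \cite{AFW}, \cite{Ku}. For commensurability, a search finds a common cover when there is one, but gives no way to stop when there is none.

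Question 1. Can one decide whether two closed $3$-manifolds are commensurable?

Neumann \cite{N} asked for complete commensurability invariants, described the geometric cases and constructed invariants of graph manifolds. Casals-Ruiz, Kazachkov and Zakharov \cite{CKZ} found necessary linear conditions for the graph manifold groups that are right-angled Artin groups of trees. Dani, Stark and Thomas \cite{DST} classified certain $2$-stratifold groups. Behrstock and Neumann \cite{BN} classified non-geometric $3$-manifold groups with enough non-arithmetic hyperbolic pieces up to quasi-isometry. Assuming a conjecture on covers of cusps, they also classified some of them up to commensurability. They single out the manifolds whose pieces are all arithmetic hyperbolic as the essential remaining case. We call these manifolds {\it totally arithmetic}.

Question 2. When are two totally arithmetic $3$-manifolds commensurable?

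An arithmetic piece has a dense commensurator. Two such pieces therefore have infinitely many essentially different common covers, and fitting these together is a positivity problem for a linear system in infinitely many unknowns.

Theorem \ref{criterion} answers Question 2. It separates this system into a finite condition on congruence subgroups and one condition at each of finitely many primes. The condition at a prime asks for a positive solution of a finite linear system with one real parameter. Theorem \ref{main} answers Question 1: {\it commensurability of closed $3$-manifolds, and of their fundamental groups, is decidable.}

Sections 3--6 treat the totally arithmetic case and are the main contribution. The other cases are more elementary. They are included in Section 7 for lack of a published reference. Building common covers from weights goes back to Leighton \cite{Le}. The congruence subgroup property is used in a similar way in the study of Hecke operators on non-congruence groups \cite{Be}. Positive polynomial solutions of linear systems play a similar role for finite equivalence of Markov chains \cite{MT}, \cite{EMT}.

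\section{$3$-manifolds and their graphs.}

Manifolds are given by triangulations. One can compute their prime and JSJ decompositions, the geometries, Seifert invariants and gluing maps of the pieces, and holonomy matrices of hyperbolic pieces over number fields. Oriented homeomorphism is decidable. See \cite{AFW}, \cite{Ku} for these facts. Arithmeticity can be read off from traces \cite[Chapter 8]{MR}.

Until Theorem \ref{main}, $M$ and $N$ are closed, oriented, irreducible and non-geometric. After passing to finite covers, their Seifert pieces are products $\Sigma\times S^1$ with $\Sigma$ oriented and of positive genus \cite[Lemma 2.1]{DLW}. We need the following consequence of the work of Wise.

\begin{prop}\label{merge}{\upshape(\cite[Proposition 4.2]{DLW})}
Choose a finite cover of each JSJ piece of $M$. For every sufficiently divisible $\ell$, the manifold $M$ has a finite cover in which each piece factors through the chosen cover, and each torus over a JSJ torus $e$ corresponds to the subgroup $\ell H_1(e;\Z)$.
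\end{prop}

We pass to further covers, found by search, with two more properties. Every arithmetic piece covers a Bianchi orbifold. The pieces are colored so that each JSJ torus $e$ lies between a white piece $P^+(e)$ and a black piece $P^-(e)$. Put $V_e=H_1(e;\Q)$, oriented from the white side. Determinants of maps $V_e\to V_{e'}$ are taken in oriented integral bases.

The two JSJ decompositions that a common cover inherits agree after an isotopy. We call the cover {\it proper} if the two orientations and the two colorings also agree. There are only four ways to orient and color $N$, so it suffices to study proper common covers.

Let $P\subset M$ and $P'\subset N$ be pieces of the same color. A {\it correspondence} is a connected oriented manifold $Q$ with orientation preserving finite coverings $\alpha:Q\to P$ and $\beta:Q\to P'$. A boundary torus $T$ of $Q$ has {\it type} $(e,e',L)$, where $e=\alpha(T)$, $e'=\beta(T)$ and $L=\beta_*\alpha_*^{-1}:V_e\to V_{e'}$. Let $W_Q(e,e',L)$ be the total degree of $\alpha$ on the tori of this type. Then
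\begin{equation}\label{sum}
\sum_{e',L}W_Q(e,e',L)=\deg\alpha\qquad\text{for each }e\subset\partial P.
\end{equation}
Consider a non-empty finite formal sum of correspondences with positive real coefficients. Let $W^+$ and $W^-$ be the corresponding sums of the $W_Q$ over the white and the black terms. The formal sum is a {\it solution} if it satisfies the {\it gluing equations} $W^+=W^-$.

\begin{prop}\label{glue}
$M$ and $N$ have a proper common cover if and only if there is a solution.
\end{prop}

\begin{proof}
The pieces of a proper common cover form a solution.

Conversely, take a solution. The equations are rational, so we may assume that its coefficients are. Replacing $Q$ by a connected $j$-fold cover multiplies $W_Q$ by $j$. Apply Proposition \ref{merge} to a common cover of the correspondences over each piece of $M$. We may then assume that, for a single $\ell$, every boundary torus $T$ has $\alpha_*H_1(T;\Z)=\ell H_1(\alpha(T);\Z)$.

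Clear denominators and take as many copies of each $Q$ as its coefficient says. There are equally many white and black tori of each type. Glue them in pairs by homeomorphisms commuting with $\alpha$. On a glued torus the two restrictions of $\beta$ induce the same map on homology. They therefore differ by a homeomorphism isotopic to the identity, and agree after a change in a collar. Each component of the result is a proper common cover.
\end{proof}

\section{Structure of the arithmetic pieces}

Let $P$ be an arithmetic piece. Let $K=K_P\subset\mathbb{C}$ be its imaginary quadratic field and $\OO$ the ring of integers. Identify the universal cover of the interior of $P$ with $\mathbb{H}^3$, preserving orientation if $P$ is white and reversing it if $P$ is black. Do this so that $\pi_1(P)$ becomes a subgroup $\Gamma_P$ of finite index in $\PSL_2(\OO)\subset\PGL_2(K)$. For a matrix $n$ we write $g\cdot n=gng^{-1}$.

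For $e\subset\partial P$ choose a corresponding cusp subgroup of $\Gamma_P$. The logarithm identifies $V_e$ with a $K$-line of nilpotent matrices. Choose $0\ne y_e\in V_e$ and let $n_e$ be its matrix. Choose $c_e\in\GL_2(K)$ with $n_e=c_e\cdot\mat0100$, and put $I_e=\{t\in K:ty_e\in H_1(e;\Z)\}$. Superscripts $\pm$ distinguish the two sides of $e$ when necessary.

Let $P'$ have the same field and let $e'\subset\partial P'$. The elements $g\in\PGL_2(K)$ with $g\cdot n_e=an_{e'}$ are
\[
g(a,t)=c_{e'}\begin{pmatrix}a&t\\0&1\end{pmatrix}c_e^{-1},\qquad t\in K.
\]
We say that they {\it induce} the $K$-linear map $L$ with $Ly_e=ay_{e'}$, and call $a$ the {\it multiplier}. For fixed $e$, each coset $\Gamma_{P'}g$ contains such an element. Here $e'$ and $a$ are unique, and $t$ is unique modulo $I_{e'}$.

By Mostow--Prasad rigidity a correspondence between hyperbolic pieces is, up to homotopy, a cover of $Q_g=\mathbb{H}^3/(\Gamma_P\cap g^{-1}\Gamma_{P'}g)$ for some isometry $g$. For arithmetic pieces the fields must agree, and $g$ ranges over $\PGL_2(K)$. So a formal sum of correspondences may be recorded by functions $h^{P,P'}\ge0$ on $\PGL_2(K)$ that are constant on the double cosets $\Gamma_{P'}g\Gamma_P$ and supported on finitely many of them. The sheets of $Q_g\to P$ correspond to $\Gamma_{P'}\backslash\Gamma_{P'}g\Gamma_P$. Hence on either side
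\begin{equation}\label{W}
W(e,e',L)=\sum_{t\in K/I_{e'}}h^{P,P'}(g(a,t))
\end{equation}
if $L$ is $K$-linear with multiplier $a$, and $W(e,e',L)=0$ otherwise.

For a prime $\q$ of $K$, let $d_\q(g)$ be the distance by which $g$ moves the standard vertex of the Bruhat--Tits tree of $\PGL_2(K_\q)$. For a finite set $F$ of primes and an integer $b\ge1$ put
\[
\GG_F(b)=\{g\in\PGL_2(K):d_\q(g)\le v_\q(b)\text{ for all }\q\notin F\}.
\]

\begin{lem}\label{finite}
$\GG_F(b)$ is a finite union of cosets $g\,\PSL_2(\OO[1/F])$, and these can be listed.
\end{lem}

\begin{proof}
Write $g=\gamma c\mat at01$ with $\gamma\in\PSL_2(\OO)$ and $c$ in a finite set representing the cusps. Outside $F$, the valuations of $a$ are bounded and those of $t$ are bounded below. The bounds are computable and almost all zero. Right multiplication by $\SL_2(\OO[1/F])$ allows us to change $a$ by the square of any unit of $\OO[1/F]$, and $t$ by any element of $a\OO[1/F]$. So a computable finite set of pairs $(a,t)$ suffices. Finally, each coset has a finite orbit under $\PSL_2(\OO)$, since $\PGL_2(K)$ commensurates this group.
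\end{proof}

From here through Section 6, $M$ and $N$ are totally arithmetic. Two fields then act on each $V_e$. If they have the same image in $\mathrm{End}(V_e)$, we call $e$ {\it conformal}. In that case the fields are equal, and by the orientation convention so are the actions. Otherwise the images meet in $\Q$.

An isomorphism $V_e\to V_{e'}$ is {\it admissible} if it is linear for both fields. The existence of one is an equivalence relation on the tori of $M\sqcup N$. In each class we choose the $y_e$ so that they correspond under admissible maps. An admissible map then has the same multiplier on both sides, and this multiplier is rational unless $e$ is conformal.

If all tori of $M\sqcup N$ are conformal with the same field, let $k$ be that field. Otherwise let $k=\Q$. A {\it place} is a prime $\p$ of $k$ with only one prime above it in each $K_P$. We write $\p$ for that prime too. The normalized absolute value at $\p$ of the multiplier of an admissible map is the same on both sides.

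Fix an even integer $m$, divisible by the discriminants of all $K_P$ and by the indices in $\PSL_2(\OO)$ of the normal cores of all $\Gamma_P$. Require also that all $c_e^\pm$ lie in $\GL_2(\OO[1/m])$. The preimage of $\Gamma_P$ in $\SL_2(\OO)$ contains all conjugates of the elementary matrices of level $m$. Over a local ring these generate the congruence subgroup of level $m$. So the closure of this preimage in $\prod_\q\SL_2(\OO_\q)$ contains that congruence subgroup. Put $\GG_F=\GG_F(m^2)$. Let $\Delta_F$ be the image in $\PGL_2(K)$ of the congruence subgroup of level $m$ in $\SL_2(\OO[1/F])$.

Let $F$ be a non-empty finite set of places. An {\it $F$-pattern} consists of groups $\Lambda_P$, for the pieces $P\subset M$, and sets $\Lambda(P,P')$, for the pieces $P'\subset N$. All of them lie in $\GG_F$, and they satisfy:
\begin{itemize}
\item[(i)] $\Lambda_P$ contains $\Gamma_P$ and $\Delta_F$.
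\item[(ii)] $\Lambda(P,P')$ is empty or a coset $g\Lambda_P$ invariant under left multiplication by $\Gamma_{P'}$. It is empty unless $P$ and $P'$ have the same color and field. Some $\Lambda(P,P')$ is non-empty.
\item[(iii)] For all $e,e'$, the sets $\Lambda(P^+(e),P^+(e'))$ and $\Lambda(P^-(e),P^-(e'))$ induce the same set $\LL(e,e')$ of maps $V_e\to V_{e'}$.
\end{itemize}

We now describe the condition at a place $\p$. Let $p$ be the rational prime below $\p$, and let $q\in\{p,p^2\}$ be the size of the residue field of $K_\p$. Write $|\cdot|$ for the normalized absolute value and $\|\cdot\|$ for the maximum norm. Let $\delta$ be the chordal distance on $\PP^1(K_\p)$. Put $d\eta=\max(1,|\tau|)^{-2}d\tau$ for $\eta=(\tau:1)$, where $\OO_\p$ has measure $1$.

For $s\in\R$ consider the functions $\varphi(n)=\|n\|^{-s}\varphi(\xi)$ on non-zero nilpotent matrices over $K_\p$, where $\xi=\ker n$ and $\varphi(\xi)$ is locally constant. Let $E_P(s)$ be the space of those that are $\Gamma_P$-invariant. We identify it with the space of functions on the finite set
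\[
D_P=\Gamma_P\backslash\PP^1(\OO_\p/m).
\]
For $s>1/2$ the standard intertwining operator is
\[
(A_s\varphi)(\xi)=\int\delta(\xi,\eta)^{2s-2}\varphi(\eta)\,d\eta .
\]
It passes from the parameter $s$ to $1-s$ and commutes with $\PGL_2(K_\p)$. Indeed, $|\mathrm{tr}(nn')|=\|n\|\|n'\|\delta(\ker n,\ker n')^2$, and the Jacobian of $g$ at $\ker n$ is $\|n\|/\|g\cdot n\|$.

Put $B_s=(1-p^{2-4s})A_s$. Summing a geometric series shows that the matrix of $B_s:E_P(s)\to E_P(1-s)$ consists of Laurent polynomials in $x=p^s$ with rational coefficients. So $B_s$ is defined and equivariant for all $s$. The kernel of $A_s$ is symmetric and $A_s1=(1-q^{-2s})/(1-q^{1-2s})$. Therefore
\begin{equation}\label{mean}
\int B_s\varphi\,d\eta=(1-p^{-2s})\,b(s)\int\varphi\,d\eta ,
\end{equation}
where $b(s)=1+p^{1-2s}$ if $q=p$, and $b(s)=1+p^{-2s}$ if $q=p^2$.

An $F$-pattern is {\it positive at $\p$} if there are
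\begin{itemize}
\item numbers $\theta(e)>0$, one for each torus of $M$, and
\item strictly positive functions $f_s^{P,P'}\in E_{P'}(s)\otimes E_P(s)$, continuous in $s\in\R$, one for each pair with $\Lambda(P,P')\ne\emptyset$,
\end{itemize}
such that whenever $\LL(e,e')\ne\emptyset$,
\begin{equation}\label{local}
\begin{aligned}
(B_s\otimes1)f_s^+(n^+_{e'},n^+_e)&=\theta(e)\,(B_s\otimes1)f_s^-(n^-_{e'},n^-_e),\\
(1\otimes B_s)f_s^+(n^+_{e'},n^+_e)&=\theta(e)\,(1\otimes B_s)f_s^-(n^-_{e'},n^-_e).
\end{aligned}
\end{equation}
Here $f_s^\pm$ belongs to the pair $(P^\pm(e),P^\pm(e'))$. This is a finite linear system whose coefficients are Laurent polynomials in $x$.

\begin{ex}\label{good}
Suppose that every $D_P$ is a point. Dividing the two equations shows that $\|n_e^+\|/\|n_e^-\|=\|n_{e'}^+\|/\|n_{e'}^-\|$. So the $\p$-adic change of scale across $e$ must equal that across $e'$. If $\p\nmid m$, then every $D_P$ is a point, all these norms are $1$, and all $q$ are equal. Then $f=1$, $\theta=1$ shows that every pattern is positive at $\p$.
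\end{ex}

\section{Necessary Conditions}

In this section $h$ is a solution. We show that either $h$ is supported in $\GG_\emptyset$, or it generates an $F$-pattern that is positive at every $\p\in F$.

Exchanging $\alpha$ and $\beta$ multiplies the weight of the type $(e,e',L)$ by $\det L$. So $h^*(g)=h(g^{-1})$ is a solution from $N$ to $M$. By (\ref{sum}) and connectedness, the total degree $d$ of $h$ is the same over all pieces of $M$. The same holds for the total degree $d'$ of $h^*$ over the pieces of $N$. Put
\[
\omega=\tfrac12\,(\mathbf 1+h/d+h^*/d'),
\]
where $\mathbf 1^{P,P}$ is the characteristic function of $\Gamma_P$. The family $\omega$ is indexed by pairs of pieces of $M\sqcup N$. It satisfies the gluing equations and has total degree $1$ over each piece. In this section $W=W^+=W^-$ refers to $\omega$.

Let $\Lambda(P,P')$ be the set of products $g_j\cdots g_1$ with $\omega^{P_{i-1},P_i}(g_i)>0$, $P_0=P$ and $P_j=P'$. These sets form a groupoid. Put $\Lambda_P=\Lambda(P,P)$. The supports of $\omega$ are unions of double cosets. So on either side, the maps $V_e\to V_{e'}$ induced by $\Lambda$ are exactly the composites of maps with $W>0$. Thus (iii) holds for all tori of $M\sqcup N$. We call two pieces {\it related} if $\Lambda(P,P')\ne\emptyset$, and two tori related if $\LL(e,e')\ne\emptyset$.

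Let $F_P$ be the set of primes $\p$ of $K_P$ for which $\Lambda_P$ is unbounded in $\PGL_2(K_\p)$. It is finite, because $\omega$ involves finitely many double cosets.

\begin{lem}\label{congruence}
Let $e\subset\partial P$. For each $\p\in F_P$, some element of $\LL(e,e)$ has a multiplier that generates a non-trivial power of $\p$. If $F_P\ne\emptyset$, then $\Lambda_P\supset\Delta_{F_P}$.
\end{lem}

\begin{proof}
We use two theorems, valid for any non-empty finite set $S$ of primes of $K$. First, the upper and lower elementary matrices over a non-zero ideal of $\OO[1/S]$ generate a subgroup of finite index in $\SL_2(\OO[1/S])$ \cite{Va}, \cite{Li}. Second, every subgroup of finite index in this group is a congruence subgroup \cite{Se}.

Suppose that all multipliers in $\LL(e,e)$ are units at $\p$. Then for each $e'\subset\partial P$ the multipliers in $\LL(e,e')$ have constant valuation at $\p$. So the orbit $\Lambda_P\cdot n_e$ is bounded at $\p$. It spans the matrices of trace zero, so $\Lambda_P$ is bounded, a contradiction.

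Hence there is a multiplier $a$ such that the set $S$ of primes at which $a$ is not a unit contains $\p$. The group $\Lambda_P$ contains $\exp(tn_e)$ for all $t\in\sum_{j\in\Z}a^jI_e$. This sum contains a non-zero ideal of $\OO[a,a^{-1}]=\OO[1/S]$. Conjugating by $\Gamma_P$ gives a second such unipotent group with a different fixed point. Move the two fixed points to $0$ and $\infty$ by an element of $\GL_2(K)$, which commensurates $\SL_2(\OO[1/S])$. The first theorem shows that $\Lambda_P$ contains a subgroup of finite index in $\PSL_2(\OO[1/S])$. That subgroup contains an element whose multiplier $a_\p$ at $e$ is as required.

Repeat the argument with $a=\prod_{\p\in F_P}a_\p$, so that $S=F_P$. By the second theorem, the preimage of $\Lambda_P$ in $\SL_2(\OO[1/S])$ is cut out by an open subgroup of $\prod_{\q\notin S}\SL_2(\OO_\q)$. This open subgroup contains the closure of the preimage of $\Gamma_P$, and hence the subgroup of level $m$.
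\end{proof}

\begin{lem}\label{pattern}
There is a set $F$ of places with $F_P=F$ for all $P$, and $\Lambda(P,P')\subset\GG_F$ for all $P,P'$. If $F\neq\emptyset$, then $\Lambda$ defines an $F$-pattern.
\end{lem}

\begin{proof}
Related pieces have the same field and the same $F_P$. Let $e$ lie between $P$ and $P_1$, and let $\p\in F_P$. The multiplier $a_\p$ of Lemma \ref{congruence} is also a multiplier of $\Lambda_{P_1}$. So $F_{P_1}$ contains every prime at which $a_\p$ is not a unit. If $k\ne\Q$, this gives $F_P=F_{P_1}$.

If $k=\Q$, it shows that the set $F$ of rational primes below $F_P$ does not depend on $P$. Suppose that some $p\in F$ splits in some $K_P$. Then $a_\p$ is not rational, so all tori of $P$ are conformal and its neighbors have the same field. By connectedness all tori of $M\sqcup N$ are conformal with one field, contrary to $k=\Q$. So $F$ consists of places.

For $\q\notin F$, the group $\Lambda_P$ fixes a point $z$ of the tree at $\q$. If $g\in\Lambda(P,P')$, then $\Lambda_{P'}$ fixes $gz$. A point fixed by $\Gamma_P$ or $\Gamma_{P'}$ is fixed by the subgroup of level $m$, and so lies within $v_\q(m)$ of the standard vertex. Hence $d_\q(g)\le2v_\q(m)$. The last assertion now follows from Lemma \ref{congruence}.
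\end{proof}

\begin{prop}\label{necessary}
This pattern is positive at every $\p\in F$.
\end{prop}

\begin{proof}
Fix a class of related pieces. On the sum of the $E_P(s)$ over this class define
\[
(T_s\varphi)_P(n)=\sum_{P'}\ \sum_{\Gamma_{P'}g}\omega^{P,P'}(g)\,\varphi_{P'}(g\cdot n).
\]
This is a non-negative matrix indexed by $\bigsqcup D_P$. Its diagonal is positive. It is irreducible, because by strong approximation $\Delta_F$ is dense in $\PSL_2(K_\p)$, which is transitive on $\PP^1(K_\p)$. Let $\psi_s$ be its positive Perron eigenvector, normalized to have sum $1$. It depends continuously on $s$.

We have $B_sT_s=T_{1-s}B_s$. For $s>1/2$ the vector $B_s\psi_s$ is positive. So $T_s$ and $T_{1-s}$ have the same Perron eigenvalue for these $s$, and by symmetry for all $s$. Thus $B_s\psi_s$ is always a multiple of $\psi_{1-s}$. By (\ref{mean}),
\begin{equation}\label{mu}
B_s\psi_s=(1-p^{-2s})\,\mu(s)\,\psi_{1-s},
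\end{equation}
where $\mu$ is positive and continuous and depends only on the class.

Now fix a class of related tori. Their white pieces lie in one class and their black pieces in another. We mark these two classes by $\pm$. By (\ref{W}), both evaluation maps $\varphi\mapsto(\varphi(n_e^\pm))_e$ intertwine $T_s$ with the same irreducible matrix
\[
U_s(e,e')=\sum_LW(e,e',L)\,|a|^{-s}.
\]
A positive eigenvector of $U_s$ is unique up to a scalar. So there is $\lambda(s)>0$ with
\begin{equation}\label{lambda}
\psi_s^+(n_e^+)=\lambda(s)\,\psi_s^-(n_e^-)\qquad\text{for all $e$ in the class.}
\end{equation}

The function $\varphi_s=\psi_s\psi_{1-s}/\psi_1$ lies in $\bigoplus E_P(0)$. The matrix $T_0$ is stochastic and primitive. Hence $T_0^j\varphi_s$ tends to a constant $Z(s)>0$, which is continuous in $s$. By (\ref{lambda}), the evaluations of $\varphi_s^+$ and $\varphi_s^-$ differ by the factor $\lambda(s)\lambda(1-s)/\lambda(1)$. Applying $U_0^j$ and letting $j\to\infty$ gives
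\begin{equation}\label{Z}
\lambda(s)\,\lambda(1-s)\,Z^-(s)=\lambda(1)\,Z^+(s).
\end{equation}

For related $P\subset M$ and $P'\subset N$ put
\[
f_s^{P,P'}=\frac{\psi_{P',s}\otimes\psi_{P,s}}{\mu(s)Z(s)}.
\]
By (\ref{mu}), $(B_s\otimes1)f_s=(1-p^{-2s})\,\psi_{P',1-s}\otimes\psi_{P,s}/Z(s)$, and there is a symmetric formula for $1\otimes B_s$. By (\ref{lambda}) and (\ref{Z}), both equations (\ref{local}) hold if $\theta(e)$ is the number $\lambda(1)$ of the class of $e$.
\end{proof}

\section{Realizations of covers.}

We now build a solution from a positive pattern. The first lemma is a one-variable form of the local-global principle of \cite{EMT}. A vector is called positive if all its entries are.

\begin{lem}\label{polya}
For a matrix $S(x)$ of real Laurent polynomials the following are equivalent.
\begin{itemize}
\item[(a)] $S(x)f(x)=0$ has a continuous positive solution on $(0,\infty)$.
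\item[(b)] For each $x_0>0$, some positive vector is a limit of vectors in $\ker S(x_j)$, where $x_j\to x_0$ and $x_j\ne x_0$.
\item[(c)] $Sf=0$ has a solution whose entries are non-zero polynomials with non-negative coefficients.
\end{itemize}
\end{lem}

\begin{proof}
Only (b)$\Rightarrow$(c) needs proof. The kernel of $S$ over the principal ideal domain $\R[x^{\pm1}]$ is a direct summand. A basis of it is therefore independent at every $x>0$. It spans $\ker S(x)$ for all but finitely many $x$. So (b) gives, for each $x_0$, a polynomial solution that is positive near $x_0$.

There is also a polynomial solution that is positive for all large $x$. Otherwise, order $\R(x)$ by the behavior at infinity. Stiemke's alternative, which holds over every ordered field, gives a row $y$ with $yS\ge0$ and $yS\ne0$. Evaluating at a large $x_0$ contradicts the previous paragraph. The same argument applies near $0$.

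Suppose that $f$ and $g$ are polynomial solutions, with $f$ positive on $(0,b]$ and $g$ positive on $[a,c]$, where $0<a<b<c$. Choose $x_1\in(a,b)$. For large $j$, the solution $f+(x/x_1)^jg$ is positive on $(0,c]$. Indeed, the first term dominates on $(0,a]$, the second dominates on $[b,c]$, and both are positive in between. The same holds with $[a,\infty)$ in place of $[a,c]$. By compactness, finitely many such steps give a polynomial solution that is positive on $(0,\infty)$. By P\'olya's theorem, its product with a high power of $1+x$ has non-negative coefficients.
\end{proof}

\begin{lem}\label{far}
Let a pattern be positive at $\p$. For the pairs with $\Lambda(P,P')\ne\emptyset$ there are locally constant, compactly supported functions $h_\p^{P,P'}\ge0$ on $\PGL_2(K_\p)$ with the following properties. They are invariant under $\Gamma_{P'}$ on the left and $\Gamma_P$ on the right. Their supports meet every coset of $\PSL_2(K_\p)$. The integrals
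\[
R_\p^\pm(e,e',a)=\int_{K_\p}h_\p^\pm(g(a,t))\,dt
\]
satisfy $R_\p^+=\theta(e)R_\p^-$ whenever $a$ is the multiplier of some $L\in\LL(e,e')$.
\end{lem}

\begin{proof}
By Lemma \ref{polya}, the system (\ref{local}) has a polynomial solution $f_s=\sum_{\nu\in p^{\Z}}f(\cdot,\cdot,\nu)\,\nu^s$ with non-negative coefficients. Multiply it by $(1+x)^3$ and by a high power of $x$. Then each entry has four consecutive positive coefficients, and $f(\cdot,\cdot,\nu)=0$ unless $\nu\ge\nu_0$. We may take $\nu_0$ as large as we like.

For $g\in\PGL_2(K_\p)$ put $\nu(g)=\|g\|^2/|\det g|$. If $\nu(g)\ge\nu_0$, a primitive integral matrix representing $g$ has rank one modulo $m$. So it has an image and a kernel in $\PP^1(\OO_\p/m)$. Put
\[
h_\p(g)=f(\operatorname{im}g,\ker g,\nu(g)),
\]
and $h_\p(g)=0$ if $\nu(g)<\nu_0$. This function has the required invariance. Its support contains $\mathrm{diag}(a,1)$ for all $a$ of two consecutive valuations, so it meets every coset of $\PSL_2(K_\p)$.

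We compute $R_\p$ on one side. Put $\rho=\|n_e\|$, $\rho'=\|n_{e'}\|$, $\xi=\ker n_e$ and $\xi'=\ker n_{e'}$. The Iwasawa decompositions of $c_e$ and $c_{e'}$ give
\[
g(a,t)=\kappa'\begin{pmatrix}a_1&\tau\\0&1\end{pmatrix}\kappa^{-1},\qquad
|a_1|=|a|\rho'/\rho,\qquad d\tau=\rho'\,dt.
\]
Here $\kappa,\kappa'\in\GL_2(\OO_\p)$ take $(1:0)$ to $\xi,\xi'$.

Suppose that $|a|\le1$, so that $|a_1|$ is bounded. For large $\nu_0$, the conditions $\nu(g)\ge\nu_0$ and $\max(1,|\tau|)^2/|a_1|\ge\nu_0$ are equivalent, and they force $|a_1|\le|m|\max(1,|\tau|)$. Under these conditions, modulo $m$ we have $\ker g=\xi$ and $\operatorname{im}g=\eta:=\kappa'(\tau:1)$. Moreover $\nu(g)=\delta(\eta,\xi')^{-2}/|a_1|$. Hence $R_\p=R_1(|a|)$, where for $u\in p^{\Z}$
\[
R_1(u)=\frac1{\rho'}\int f\Big(\eta,\ \xi,\ \frac{\rho}{u\rho'\,\delta(\eta,\xi')^2}\Big)\frac{d\eta}{\delta(\eta,\xi')^2}.
\]
If $|a|\ge1$, apply the same argument to $g^{-1}$. This exchanges image and kernel, and replaces $(a_1,\tau)$ by $(1/a_1,-\tau/a_1)$. We get $R_\p=R_2(|a|)$, where
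\[
R_2(u)=\frac u{\rho}\int f\Big(\xi',\ \eta,\ \frac{u\rho'}{\rho\,\delta(\eta,\xi)^2}\Big)\frac{d\eta}{\delta(\eta,\xi)^2}.
\]
For $s>1/2$, summing over all $u\in p^{\Z}$ under the integrals gives
\[
\sum_uR_1(u)\,u^{-s}=(A_s\otimes1)f_s(n_{e'},n_e),\qquad
\sum_uR_2(u)\,u^{s-1}=(1\otimes A_s)f_s(n_{e'},n_e).
\]
These convergent series determine their coefficients. So (\ref{local}) gives $R_i^+=\theta(e)R_i^-$ for $i=1,2$.
\end{proof}

\begin{thm}\label{criterion}
Totally arithmetic manifolds $M$ and $N$ have a proper common cover if and only if one of the following holds.
\begin{itemize}
\item[(A)] The gluing equations have a solution supported in $\GG_\emptyset$.
\item[(B)] For some non-empty finite set $F$ of places there is an $F$-pattern that is positive at every $\p\in F$.
\end{itemize}
\end{thm}

\begin{proof}
Necessity follows from Proposition \ref{glue}, Lemma \ref{pattern} and Proposition \ref{necessary}. Condition (A) is sufficient by Proposition \ref{glue}.

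Assume (B). Let $h^{P,P'}$ equal $\prod_{\p\in F}h_\p^{P,P'}$ on $\Lambda(P,P')$ and $0$ elsewhere. It is constant on double cosets, and by Lemma \ref{finite} it is supported on finitely many. If $\Lambda(P,P')\ne\emptyset$ then $h^{P,P'}\ne0$, because $\Delta_F$ is dense in $\prod_{\p\in F}\PSL_2(K_\p)$.

If $L\notin\LL(e,e')$, then $W^+(e,e',L)=W^-(e,e',L)=0$. Let $L\in\LL(e,e')$ and consider one side. The $t$ with $g(a,t)\in\Lambda(P,P')$ form a coset $t_0+aJ_e$, where $J_e=\{t:\exp(tn_e)\in\Lambda_P\}$. The summand in (\ref{W}) is periodic under both $I_{e'}$ and $aI_e$. Therefore
\[
W(e,e',L)=\frac1{\det L}\sum_{t\in J_e/I_e}\ \prod_{\p\in F}h_\p(g(a,t_0+at)).
\]
The group $J_e$ contains a non-zero ideal of $\OO[1/F]$ and has bounded denominators outside $F$. Let $\bar I_e$ be the closure of $I_e$ in $\prod_{\p\in F}K_\p$. Then $J_e/I_e$ maps onto $(\prod_{\p\in F}K_\p)/\bar I_e$ with finite kernel. So the sum is a constant multiple of an integral:
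\[
W^\pm(e,e',L)=\frac{C^\pm(e)}{\det L}\prod_{\p\in F}|a|_\p^{-1}R_\p^\pm(e,e',a),
\]
where $C^\pm(e)>0$ does not depend on $e'$ or $L$. By Lemma \ref{far}, $W^+(e,e',L)=\Theta(e)W^-(e,e',L)$ for numbers $\Theta(e)>0$.

Let $d(P)$ be the total degree of $h$ over $P$. Summing over $e'$ and $L$ and using (\ref{sum}) gives $d(P^+(e))=\Theta(e)\,d(P^-(e))$. Some $d(P)$ is positive, so all of them are. Then the functions $h^{P,P'}/d(P)$ form a solution, and Proposition \ref{glue} applies.
\end{proof}

\section{Bounding the set of places}

To obtain an algorithm we must confine $F$ to a computable finite set. Put $K_m=\prod_{\q\mid m}K_\q$, and define $k_m$ likewise. Choose a power $m_1$ of $m$ with the following property. Every $\pi\equiv1\pmod{m_1}$ in $k$ has a square root $\sigma\in k_m$ such that all matrices $c_e^\pm\cdot\mathrm{diag}(\sigma,\sigma^{-1})$ are integral and congruent to $1$ modulo $m$.

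Divide the primes of $k$ not dividing $m$ into ray classes modulo $m_1$, or into residue classes if $k=\Q$. Being a place depends only on the class. Every class contains primes, so a search finds one in each. Let $F_0$ consist of those representatives that are places, together with the places dividing $m$.

\begin{lem}\label{exchange}
If (B) holds, then it holds with $F\subset F_0$.
\end{lem}

\begin{proof}
Let $\p\in F-F_0$ and let $\p'\in F_0$ be in the same class. Put $F'=(F-\{\p\})\cup\{\p'\}$. We construct an $F'$-pattern with the same non-empty $\Lambda(P,P')$ and the same non-empty $\LL(e,e')$. It is then positive at the places of $F-\{\p\}$, and at $\p'$ by Example \ref{good}. The lemma follows by induction.

Choose $\pi\equiv1\pmod{m_1}$ generating $\p'\p^{-1}$, and let $\sigma$ be as above. For each field $K=K_P$ define homomorphisms $\Phi:K^*\to K^*$ and $\Psi:\GL_2(K)\to\GL_2(K_m)$ by
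\[
\Phi(a)=a\,\pi^{v_\p(a)},\qquad\Psi(g)=\sigma^{v_\p(\det g)}g.
\]
Then $\det\Psi(g)=\Phi(\det g)$. Also $\Psi$ is the inclusion on $\SL_2(K)$, it equals $\Phi$ on scalars, and $\Phi(\pi)=1$.

Let $\UU\subset\SL_2(K_m)$ be the product of the full groups $\SL_2(K_\q)$ for $\q\in F$ and the subgroups of level $m$ for $\q\notin F$. By strong approximation it is the closure of the congruence subgroup defining $\Delta_F$. The same holds for $\Delta_{F'}$.

For $X=\Lambda_P$ or $X=\Lambda(P,P')$, let $\tilde X$ be the preimage in $\GL_2(K)$. Let $X'$ be the image in $\PGL_2(K)$ of
\[
\{g\in\GL_2(K)\cap\Psi(\tilde X)\,\UU:\ d_\q(g)=0\text{ if }\q\nmid m\text{ and }\q\notin F'\}.
\]
Give $\GL_2(K_m)$ the group topology in which $\SL_2(K_m)$ is open. Then $\Psi(\tilde X)\UU$ is the closure of $\Psi(\tilde X)$. So $\Lambda_P'$ is a group containing $\Gamma_P$ and $\Delta_{F'}$, and $\Lambda'(P,P')$ is empty or a $\Gamma_{P'}$-invariant coset of it. Both lie in $\GG_{F'}$. It remains to show that on each side the multipliers of $\Lambda'$ from $e$ to $e'$ are the images under $\Phi$ of those of $\Lambda$. Since $\pi\in k$, this gives (iii) and the statements about non-emptiness.

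With $\sigma_1=\sigma^{v_\p(a)}$ we have
\[
\sigma_1\begin{pmatrix}a&t\\0&1\end{pmatrix}\begin{pmatrix}\sigma_1&z\\0&\sigma_1^{-1}\end{pmatrix}
=\begin{pmatrix}\Phi(a)&t+\sigma_1az\\0&1\end{pmatrix}.
\]
Hence, if $t$ and $t'$ are close enough in $K_m$,
\begin{equation}\label{close}
g(\Phi(a),t')\in\Psi(g(a,t))\,\UU .
\end{equation}
If $g(a,t)\in\Lambda(P,P')$, take such a $t'$ in $\OO[1/m]$. Then $g(\Phi(a),t')\in\Lambda'(P,P')$.

Conversely, let $g(a',t')\in\Lambda'(P,P')$. Then $b\,g(a',t')\in\Psi(g)\UU$ for some $b\in K^*$ and $g\in\tilde\Lambda(P,P')$. Determinants show that $v_\p(b)=0$, so we can absorb $b$ into $g$. If $\p'\notin F$, then $v_{\p'}(\det g)$ is even, and we make it zero by multiplying $g$ by a power of $\pi$.

Put $a=\det g\,\det c_e/\det c_{e'}$. Then $\Phi(a)=a'$, and $a$ is a unit at all $\q\nmid m$ outside $F$. Take $t\in\OO[1/m]$ close to $t'$. The matrix $g^{-1}g(a,t)$ has determinant $1$ and lies in $\UU$ by (\ref{close}). It is integral at all $\q\nmid m$ outside $F$. So it represents an element of $\Delta_F$, and $g(a,t)\in\Lambda(P,P')$.
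\end{proof}

\begin{thm}\label{arith}
One can decide whether two totally arithmetic manifolds have a proper common cover.
\end{thm}

\begin{proof}
By Lemma \ref{finite}, condition (A) is a finite linear program. By Lemmas \ref{exchange} and \ref{finite}, there is a computable finite list of candidates for the pattern in (B). Conditions (i) and (ii) are checked on coset representatives.

For (iii), note that the multipliers on either side have bounded valuations outside $F$. The sets of induced maps are invariant under a computable subgroup of finite index in the $F$-units of $k$. This subgroup has finite index in the $F$-units of $K_P$, because places do not split. So only finitely many $L$ have to be tested. For each of them, $t$ has bounded denominators outside $F$ and matters only modulo a non-zero ideal of $\OO[1/F]$. So each test is finite.

Finally, by Lemma \ref{polya}(b), positivity at $\p$ is a first-order sentence about real numbers, with the $\theta(e)$ quantified existentially. Tarski's algorithm decides it.
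\end{proof}

\section{The remaining manifolds.}

Now suppose that $M$ is not totally arithmetic. Let $P=\Sigma\times S^1$ and $P'=\Sigma'\times S^1$ be Seifert pieces with the product orientations. Let $z,z'$ be their fibers and $b_e,b_{e'}$ the oriented boundary curves of $\Sigma,\Sigma'$. Put $\chi=\chi(\Sigma)/\chi(\Sigma')$. A type $(e,e',L)$ has {\it ratio} $r$ if
\[
Lz=rz',\qquad Lb_e=\lambda b_{e'}+yz',\qquad r\lambda>0 .
\]

\begin{lem}\label{seifert}
Let $W\ge0$ be a non-zero, finitely supported, rational function of types. Then $W$ is proportional to some $W_Q$ over $(P,P')$ if and only if all its types have the same ratio and, for some $d$,
\begin{equation}\label{S}
\sum_{e',L}W=d\ \text{ for each }e,\qquad\sum_{e,L}|\lambda|W=\chi d\ \text{ for each }e',\qquad\sum_{e,e',L}yW=0 .
\end{equation}
\end{lem}

\begin{proof}
A correspondence is a product $\Sigma_Q\times S^1$, and after an isotopy both coverings preserve fibers. Say the fiber maps to $jz$ and $j'z'$, with $j>0$. Say a boundary curve of $\Sigma_Q$ maps to $ib_e+xz$ and $i'b_{e'}+x'z'$. Its torus has degree $ij$ over $e$, and $r=j'/j$, $\lambda=i'/i$, $y=(x'-rx)/i$. The first two equations compare the degrees of $\Sigma_Q$ over $\Sigma$ and $\Sigma'$. The third holds because $\sum x=\sum x'=0$.

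Conversely, scale $W$ so that $W$, $\lambda W$ and $yW$ are integers, and take two circles for each type. An orientable surface $\Sigma$ of positive genus has a connected cover of degree $D$ with any prescribed partitions of $D$ over its boundary curves, provided the total number of parts has the parity of $D\chi(\Sigma)$ \cite[Lemma 3.2]{N2}. This gives covers of $\Sigma$ and $\Sigma'$ of degrees $2d$ and $2\chi d$, in which our circles have degrees $W$ and $|\lambda|W$.

The two covers have the same Euler characteristic. Identify them with one surface $\Sigma_Q$, matching the circles, and matching the orientations exactly when $r>0$. Call the coverings $\alpha_0,\beta_0$. By the third equation there is a map $w:\Sigma_Q\to S^1$ of degree $yW$ on each circle. With $r=j'/j$ and $j>0$, put $\alpha(x,\zeta)=(\alpha_0(x),\zeta^j)$ and $\beta(x,\zeta)=(\beta_0(x),w(x)\zeta^{j'})$. Then $W_Q=2jW$.
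\end{proof}

The idea that rigidity spreads from one hyperbolic piece to the next comes from \cite{BN}.

\begin{lem}\label{list}
One can compute a finite list containing every $Q_g$ that underlies a hyperbolic correspondence in some solution.
\end{lem}

\begin{proof}
Let $P$ be non-arithmetic. By Margulis's theorem the commensurator of $\Gamma_P$ is a lattice, and its covolume has an explicit universal lower bound \cite{Me}. This bounds the degrees of $Q_g$ over $P$ and $P'$. The covers of bounded degree and the isometries between them can be listed \cite{GHH}.

Let $P$ be arithmetic. Suppose that for one torus $e\subset\partial P$ we know positive upper and lower bounds for $\det L$ in all solutions. Choose $\Gamma_P$-conjugates $n_1,n_2,n_3$ of $n_e$ with distinct kernels. They form a basis of the matrices of trace zero. We have $g\cdot n_i=a_in_i'$, where the $n_i'$ have bounded denominators and the complex numbers $a_i^{\pm1}$ are bounded. For $i\ne j$,
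\[
0\ne\mathrm{tr}(n_in_j)=a_ia_j\,\mathrm{tr}(n_i'n_j').
\]
Since $\OO$ is discrete in $\mathbb{C}$, the products $a_ia_j$ lie in a computable finite set, and hence so do the $a_i$. So the adjoint matrix of $g$ has bounded denominators, and Lemma \ref{finite} gives the list for $P$.

Such bounds on $\det L$ are available if the piece across $e$ is hyperbolic and its list is known. They are also available if that piece is a Seifert piece. To see this, take a correspondence over it in a solution. For each of its types, $e$ faces a hyperbolic piece exactly when $e'$ does. In that case $L$ is a similarity of the cusp shapes, so $r\lambda=\det L=r^2c(e,e')$ for a computable $c(e,e')>0$. Suppose that the two Seifert pieces have $l$ and $l'$ tori facing hyperbolic pieces. Summing (\ref{S}) over these gives $\sum W=ld$ and $|r|\sum cW=l'\chi d$. This bounds $|r|$, and hence $\det L$, above and below.

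Since $M$ is connected and not totally arithmetic, these steps reach every hyperbolic piece.
\end{proof}

\begin{prop}\label{mixed}
If $M$ is not totally arithmetic, one can decide whether $M$ and $N$ have a proper common cover.
\end{prop}

\begin{proof}
By the two lemmas, a solution amounts to a non-zero, finitely supported function $W\ge0$ with two properties. On each hyperbolic pair it is a non-negative combination of the listed $W_{Q_g}$. On each Seifert pair every type has a ratio, and the part of each ratio satisfies (\ref{S}).

Suppose that $e$ and $e'$ each lie between two Seifert pieces. The two fibers $z,\bar z$ form a basis of $V_e$, so $L$ is determined by the two ratios $r,\bar r$. Writing $b_e=u_ez+v_e\bar z$, we get
\[
\lambda=\bar r\,v_e/v_{e'},\qquad y=ru_e-\lambda u_{e'} .
\]
If a Seifert piece $P\subset M$ has a hyperbolic neighbor, its ratios lie in a computable finite set by Lemma \ref{list}. If it has none, put $u(P)=\sum_eu_e$. Given the first two equations of (\ref{S}), the third reads $|r|u(P)=\chi u(P')$. This determines $|r|$ unless $u(P)=0$. In that last case we call $P$ {\it free}, and its equations do not involve $|r|$.

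Take a solution, and let $\epsilon>0$ be so small that all its ratios satisfy $\epsilon<|r|<1/\epsilon$. Write each ratio at a free piece as a convex combination of the two numbers in $\{\pm\epsilon,\pm1/\epsilon\}$ that have its sign. Redistribute $W$ accordingly, using the product distribution on a torus between two free pieces. For fixed signs, the equations at a piece are affine in the ratios of its neighbors. At a free piece they do not involve its own $|r|$. So the result is again a solution.

Allowing only these four ratios at free pieces gives a finite linear system whose coefficients are rational functions of $\epsilon$. A solution exists if and only if this system has a non-zero non-negative solution for all small $\epsilon>0$. For the ``if'' direction, take $\epsilon$ rational. Tarski's algorithm decides this condition.
\end{proof}

Together with Theorem \ref{arith}, this leads to the answer to Question 1.

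\begin{thm}\label{main}
There is an algorithm that decides whether two closed $3$-manifolds have a common finite cover. There is also an algorithm that decides whether their fundamental groups are commensurable.
\end{thm}

\begin{proof}
Pass to orientation covers. It suffices to decide whether two oriented manifolds have an oriented common cover, and to try both orientations of $N$.

Suppose first that both are aspherical. Having a given geometry is a commensurability invariant. The non-geometric case is settled by Theorem \ref{arith} and Proposition \ref{mixed}, with $M$ and $N$ exchanged if necessary. The geometric cases are known.
\begin{itemize}
\item There is one class for each of $\mathbb{E}^3$ and $\mathbb{H}^2\times\R$. For Nil and $\widetilde{\SL}_2$ the oriented class is given by the sign of the Euler number \cite{N}.
\item For Sol the class is given by the real quadratic field of the monodromy $A$ \cite{N}. Orientation is irrelevant here, because $A-A^{-1}$ defines an orientation reversing self-covering of the torus bundle.
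\item Arithmetic hyperbolic manifolds are classified by the invariant trace field, as a subfield of $\mathbb{C}$, and the invariant quaternion algebra \cite[Section 8.4]{MR}.
\item For non-arithmetic hyperbolic manifolds, the degree of a least common cover is bounded as in Lemma \ref{list}.
\end{itemize}

In general, residual finiteness allows us to pass to covers, found by search, of the form $M=M_1\#\cdots\#M_n\#\,l(S^2\times S^1)$ with each $M_i$ aspherical. We do the same for $N$. The number $\varepsilon(M)=n+l-1=-\chi(\pi_1M)$ is multiplicative in covers. If $\varepsilon(M)\le0$, then $M$ is $S^3$, $S^2\times S^1$ or aspherical, and we are done. So assume $\varepsilon(M),\varepsilon(N)>0$. After passing to further covers, $l\ge1$ for both.

For aspherical summands $M_i$ and $N_j$, let $C_{ij}\subset\Q^2$ be the cone generated by the pairs of degrees of their oriented common covers. By the aspherical case we can decide whether $C_{ij}=\{0\}$. Suppose that it is not.

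If $M_i$ is covered by a torus bundle or by the product of a surface and a circle, then some common cover has an orientation preserving self-covering of degree greater than $1$. So $C_{ij}$ is the open quadrant together with $0$. Otherwise homeomorphic finite covers of $M_i$ have equal degrees \cite{YW}. Comparing two common covers through their fiber product over $N_j$ then shows that $C_{ij}$ is a ray. We find this ray by searching for one common cover.

The aspherical summands of a $d$-fold cover of $M$ are the components of the induced $d$-fold covers of the $M_i$. Since $l\ge1$, every family of $d$-fold covers of the $M_i$ comes from a connected cover of $M$. That cover is determined as an oriented manifold by these summands and by $\varepsilon$. So $M$ and $N$ have an oriented common cover if and only if there are $(x_{ij},y_{ij})\in C_{ij}$ with
\[
\sum_jx_{ij}=\frac1{\varepsilon(M)}\ \text{ for all }i,\qquad
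\sum_iy_{ij}=\frac1{\varepsilon(N)}\ \text{ for all }j.
\]
This is decided by linear programming.

For groups, recall that closed aspherical $3$-manifolds are determined by their fundamental groups, and that free product decompositions into indecomposable factors are unique. So the same procedure applies, with the $C_{ij}$ defined by unoriented common covers.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFW} M. Aschenbrenner, S. Friedl, H. Wilton, Decision problems for $3$-manifolds and their fundamental groups, Geom. Topol. Monogr. 19, 201--236 (2015).

\bibitem{BN} J. Behrstock, W. Neumann, Quasi-isometric classification of non-geometric $3$-manifold groups, J. Reine Angew. Math. 669, 101--120 (2012).

\bibitem{Be} G. Berger, Hecke operators on noncongruence subgroups, C. R. Acad. Sci. Paris 319, 915--919 (1994).

\bibitem{CKZ} M. Casals-Ruiz, I. Kazachkov, A. Zakharov, On commensurability of some right-angled Artin groups II: RAAGs defined by paths, arXiv:1803.00971.

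\bibitem{DST} P. Dani, E. Stark, A. Thomas, Commensurability for certain right-angled Coxeter groups and geometric amalgams of free groups, arXiv:1610.06245.

\bibitem{DLW} P. Derbez, Y. Liu, S. Wang, Chern--Simons theory, surface separability, and volumes of $3$-manifolds, J. Topol. 8, 933--974 (2015).

\bibitem{EMT} M. Einsiedler, R. Mouat, S. Tuncel, When does a submodule of $(\R[x_1,\dots,x_k])^n$ contain a positive element?, Monatsh. Math. 140, 267--283 (2003).

\bibitem{GGH} J.C. G\'omez-Larra\~naga, F. Gonz\'alez-Acu\~na, W. Heil, $2$-stratifold spines of closed $3$-manifolds, arXiv:1707.05663.

\bibitem{GHH} O. Goodman, D. Heard, C. Hodgson, Commensurators of cusped hyperbolic manifolds, Experiment. Math. 17, 283--306 (2008).

\bibitem{Ku} G. Kuperberg, Algorithmic homeomorphism of $3$-manifolds as a corollary of geometrization, Pacific J. Math. 301, 189--241 (2019).

\bibitem{Le} F.T. Leighton, Finite common coverings of graphs, J. Combin. Theory Ser. B 33, 231--238 (1982).

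\bibitem{Li} B. Liehl, On the group $\SL_2$ over orders of arithmetic type, J. Reine Angew. Math. 323, 153--171 (1981).

\bibitem{MR} C. Maclachlan, A.W. Reid, The Arithmetic of Hyperbolic $3$-Manifolds, Springer (2003).

\bibitem{MT} B. Marcus, S. Tuncel, Matrices of polynomials, positivity, and finite equivalence of Markov chains, J. Amer. Math. Soc. 6, 131--147 (1993).

\bibitem{Me} R. Meyerhoff, A lower bound for the volume of hyperbolic $3$-orbifolds, Duke Math. J. 57, 185--203 (1988).

\bibitem{N} W. Neumann, Commensurability and virtual fibration for graph manifolds, Topology 36, 355--378 (1997).

\bibitem{N2} W. Neumann, Immersed and virtually embedded $\pi_1$-injective surfaces in graph-manifolds, Algebr. Geom. Topol. 1, 411--426 (2001).

\bibitem{Se} J.-P. Serre, Le probl\`eme des groupes de congruence pour $\SL_2$, Ann. of Math. 92, 489--527 (1970).

\bibitem{Va} L.N. Vaserstein, On the group $\SL_2$ over Dedekind rings of arithmetic type, Mat. Sb. 89, 313--322 (1972).

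\bibitem{YW} F. Yu, S. Wang, Covering degrees are determined by graph manifolds involved, Comment. Math. Helv. 74, 238--247 (1999).

\end{thebibliography}
\end{document}
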